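\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\newtheorem*{Question*}{Question}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem*{Corollary*}{Corollary}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[The $p$-primary Frey--Mazur conjecture]{The $p$-primary Frey--Mazur conjecture over function fields}
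\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the function field of a curve of genus $g$ in characteristic $p>0$.

Question: Is a non-isotrivial elliptic curve over $K$ determined up to isogeny by its $p^n$-torsion, once $p^n$ is large in terms of $g$?

We prove that it is, in every characteristic and for all reduction types. The kernel of the $n$-th Frobenius already suffices, and the bound on $p^n$ is polynomial in $g$. If $p$ exceeds a fixed multiple of $g+1$, then the Hasse invariant determines the isogeny class, and the supersingular places determine it up to a quadratic twist.
\end{abstract}

\maketitle

\section*{Introduction}

The conjecture of Frey and Mazur, which originates in \cite{Ma}, predicts that an elliptic curve over a number field is determined up to isogeny by its $N$-torsion, as soon as $N$ exceeds a bound independent of the curve. Bakker and Tsimerman \cite{BT} proved the analogue for prime $N$ over complex function fields, with a bound depending only on the gonality. Sajadi \cite[Theorem 1.1]{Sa} recently treated semistable curves over arbitrary function fields. There $N$ is prime to the characteristic, and the bound depends on the genus and the characteristic.

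These results leave open the levels $N=p^n$ in characteristic $p$. Let $K$ be the function field of a smooth, projective and geometrically connected curve of genus $g$ over a field $k$ of characteristic $p>0$.

\begin{Question*}[$\mathbf A$]
If $p^n$ is large in terms of $g$, are two non-isotrivial elliptic curves over $K$ with isomorphic $p^n$-torsion subgroup schemes isogenous?
\end{Question*}

After $n$ Frobenius pullbacks the connected-\'etale sequence of $E[p^n]$ splits. So Question (A) really concerns $\ker(F^n)$, the kernel of the $n$-th Frobenius. This is a twisted form of $\mu_{p^n}$, and we have to recover $E$ from a single Galois character of finite order. The answer is nevertheless positive:

\begin{Theorem*}
There is an absolute constant $c_0$ with the following property. If $p^n>c_0(g+1)^{480}$, then two non-isotrivial elliptic curves over $K$ with isomorphic group schemes $\ker(F^n)$ are isogenous over $K$.
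\end{Theorem*}

At infinite level, the rank one object is known to be enough: by Tsuzuki's theorem \cite{Ts}, an irreducible overconvergent $F$-isocrystal on a curve is determined by its part of minimal slope. The content of our theorem is that one finite level works for all elliptic curves at once. Splitting $N$ into its $p$-part and its prime-to-$p$ part, we can also remove the coprimality hypothesis from Sajadi's theorem:

\begin{Corollary*}
If $N$ is any integer that is large in terms of $g$ and $p$, then two non-isotrivial semistable elliptic curves over $K$ with isomorphic $N$-torsion subgroup schemes are isogenous over $K$.
\end{Corollary*}

For $n=1$, the group scheme $\ker(F)$ carries the same information as the Hasse invariant in $K^\times/K^{\times(p-1)}$, see \cite[Section 1]{Li}. We may forget even more and keep only the finite set $S(E)$ of geometric points of the base curve at which $j(E)$ takes a supersingular value.

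\begin{Question*}[$\mathbf B$]
Is a non-isotrivial elliptic curve $E$ over $K$ determined by $S(E)$, up to isogeny and twist?
\end{Question*}

\begin{Theorem*}
There is an absolute constant $c_1$ such that the following holds for $p>c_1(g+1)$ and non-isotrivial elliptic curves $E,E'$ over $K$.
\begin{enumerate}
\item If $S(E)\cap S(E')$ contains at least two thirds of $S(E)\cup S(E')$, then $E'$ is isogenous to a quadratic twist of $E$.
\item If $E$ and $E'$ have the same Hasse invariant, then they are isogenous over $K$.
\end{enumerate}
\end{Theorem*}

The constants are effective. We do not claim that the dependence on $g$ is optimal, see Remark \ref{sharp}.
\medskip

The sections are arranged as follows.

In Section \ref{sec:gen} we collect what we need about Igusa curves, and define when a pair of elliptic curves is linear modulo $p^m$.

In Section \ref{sec:ss} we deduce linearity modulo $p$ from the presence of many common supersingular places. The auxiliary differential is of a kind familiar from the theory of shared values, compare \cite{FR}.

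In Section \ref{sec:rigid} we obtain linearity modulo higher powers of $p$. The local input is a truncated relative of Chai's rigidity theorem \cite{Ch}.

In Section \ref{sec:height} we bound the height of a linear pair. As in \cite{BT}, the task is to show that few places are cusps or elliptic points. We use intersection theory on a product of Igusa curves, with Hecke amplification in the spirit of \cite{IS}.

In Section \ref{sec:isog} we descend to $\FF_{p^2}$ and conclude from Deligne's estimates.

\section{Generalities}
\label{sec:gen}

In this section we reduce to a geometric statement and fix notation. Constants implied by $\ll$ and $O(\cdot)$ are absolute, and ``large'' means larger than a suitable absolute constant.

For an ordinary elliptic curve $E$ over $K$, the Galois group acts on $E(\overline K)[p^\infty]$ through a character $\chi_E$ with values in $\ZZ_p^\times$. Modulo $p^n$ it describes the \'etale group scheme $\ker(V^n)$, which is Cartier dual to $\ker(F^n)$. So the hypothesis of our first theorem reads $\chi_E\equiv\chi_{E'}\bmod p^n$.

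If non-isotrivial curves $E,E'$ are isogenous over $\overline K$, the Galois group acts on their group of homomorphisms, which is $\ZZ$, through a quadratic character $\psi$. Then $E'$ is isogenous to the twist of $E$ by $\psi$, and $\chi_{E'}=\psi\chi_E$. A congruence $\chi_E\equiv\chi_{E'}$ modulo $p^n>2$ forces $\psi=1$. Hence it suffices to produce isogenies over $\overline K$, and we assume from now on that $k$ is algebraically closed. Frobenius changes neither $\chi_E$ nor $S(E)$, so we may also assume that the $j$-invariants are not $p$-th powers in $K$.

Accordingly, a \emph{pair} consists of two separating elements $j,j'$ of $K$, ordered so that $h:=\deg j\geq\deg j'$. It has two sets $S,S'$ of supersingular places, and two characters $\chi,\chi'$, each defined up to a quadratic character. There are at least $(p-1)/12$ supersingular invariants, so Riemann--Hurwitz gives
\begin{equation}\label{manyss}
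\#S\,\geq\,ph/12-O(g+h).
\end{equation}

Let $Y$ be a component of the compactified modular curve of full level $3$, or of level $4$ if $p=3$. It is rational, and Galois of degree at most $24$ over the $j$-line $\PP^1$, with ramification indices at most $12$. Let $I_m\to Y$ be the Igusa curve classifying generators of $\ker(V^m)$. This cover has group $(\ZZ/p^m\ZZ)^\times$, is totally ramified at the supersingular points and is \'etale elsewhere. The curve $I_m$ is Galois over $\PP^1$ and has genus $O(p^{2m})$. For all this see \cite[Chapter 12]{KM}.

It follows that the inertia group at a place $x$ of $K$ has the following image under $\chi^2\bmod p^m$, where $e$ is the ramification index of $j$ at $x$. If $j(x)$ is supersingular, the image has order $\gg p^m/e$. If $j(x)$ is ordinary and equal to $0$ or $1728$, then $p\geq5$ and the order is $o/\gcd(o,e)$, with $o=3$ or $o=2$ respectively. In all other cases it is trivial. Together with Riemann--Hurwitz this yields

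\begin{Lemma}\label{symdiff}
If $p^m$ is large and $\chi^2\equiv\chi'^2\bmod p^m$, then $j$ has ramification index $\gg p^m$ at every place of $S\setminus S'$, and so has $j'$ at every place of $S'\setminus S$. In particular $\#(S\triangle S')\ll(g+h)/p^m$.\qed
\end{Lemma}

Next we describe the supersingular points. Let $\Gamma$ be the Honda formal group over $\FF_p$ with $[p](X)=X^{p^2}$. Its endomorphism ring $\OO$ over $k$ is the maximal order of the quaternion division algebra over $\mathbb Q_p$. It is topologically generated by $X\mapsto X^p$ and the maps $X\mapsto\beta X$ with $\beta\in\FF_{p^2}$. Let $\mathcal G$ be the universal deformation of $\Gamma$ over $k[[T]]$, see \cite{LT}.

For every supersingular $y\in Y$ we identify the formal group of $E_y$ with $\Gamma$. By the Serre--Tate theorem this identifies the completed local ring of $Y$ at $y$ with $k[[T]]$. That of $I_m$ becomes $k[[X_m]]$, where $X_m$ is the coordinate of the universal generator of $\ker(V^m)\subset\mathcal G^{(p^m)}$. The order of $T$ in $X_m$ is $p^{m-1}(p-1)$. Every $\gamma\in\OO^\times$ induces compatible automorphisms $\gamma_*$ of these formal discs. Since $\mathcal G^{(p^m)}\equiv\Gamma\bmod T^{p^m}$, we have for even $m\leq n$
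\begin{equation}\label{approx}
\gamma_*(X_m)\equiv\gamma(X_m)\quad\text{and}\quad X_m\equiv X_n^{p^{n-m}}\pmod{T^{p^m}}.
\end{equation}
The stabiliser of the point in $\Gal(I_m/\PP^1)$ consists of the $(a\zeta)_*$ with $a\in\ZZ_p^\times$ and $\zeta\in\Aut(E_y)$.

A generator of $\ker(V^m)$ and the Weil pairing make $E[p^m]$ an extension of $\ZZ/p^m\ZZ$ by $\mu_{p^m}$. This defines the \emph{Serre--Tate class}
$$q\in k(I_m)^\times/k(I_m)^{\times p^m}.$$
Multiplying the generator by $a$ replaces $q$ by $q^{a^2}$. An isomorphism of $p$-divisible groups that multiplies the pairing by $\nu$ replaces $q$ by $q^\nu$. We use the following properties.
\begin{enumerate}
\item At an ordinary point, $q$ is represented by the Serre--Tate coordinate $\hat q$, and $\hat q-1$ is a local parameter \cite{Ka}. At a cusp, $q$ is the $a^2$-th power of the Tate period for some unit $a$, and each value of $a^2$ occurs at $O(1)$ cusps.
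\item Put $\varpi=\dlog q$. Comparing expansions at a cusp shows that $\varpi^{p-1}$ corresponds under Kodaira--Spencer to the square of the Hasse invariant. Hence $\varpi$ is non-zero and has poles only at the cusps. For odd $p$ it vanishes to order $p$ at the supersingular points of $I_1$. Moreover $\varpi^{p-1}$ descends to $\PP^1$. Outside $\{0,1728,\infty\}$ it has double zeros at the supersingular points and no other zeros or poles.
\item Let $Q_y\in k((X_m))^\times$ represent $q$ above a supersingular point $y$. There are units $\kappa_{y,y'}\in\ZZ_p^\times$ such that $Q_{y'}(\gamma_*X_m)=Q_y(X_m)^{\kappa_{y,y'}\Nrd(\gamma)}$ modulo $p^m$-th powers, for all $\gamma\in\OO^\times$.
\end{enumerate}

\begin{Definition}
A pair is \emph{linear modulo $p^m$} if, after choosing generators over the separable closure $K^s$, its Serre--Tate classes satisfy $q'=q^c$ for some $c\in(\ZZ/p^m\ZZ)^\times$.
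\end{Definition}

This property depends only on $k(j,j')$, and changing the generators multiplies $c$ by an arbitrary square. As $\varpi\neq0$, the class $q$ has order exactly $p^m$ over $K^s$. The Galois group acts on it through $\chi^2$, so
\begin{equation}\label{chisquare}
\text{linearity modulo $p^m$ implies }\chi^2\equiv\chi'^2\bmod p^m.
\end{equation}
Note that an element which becomes a $p^m$-th power in a separable extension already is one. Thus (\ref{chisquare}) also holds for the arithmetic Galois group of a pair defined over a finite field.

\section{Common supersingular places}
\label{sec:ss}

In this section we show that the hypothesis of our second theorem forces linearity modulo $p$.

\begin{Proposition}\label{linearp}
If $p/(g+1)$ is large and $\#(S\cap S')\geq\frac23\#(S\cup S')$, then the pair is linear modulo $p$.
\end{Proposition}

\begin{proof}
Put $f=\varpi'/\varpi\in K^s$. Then $f^{p-1}\in K$, so $\Omega=\dlog f=-\dlog f^{p-1}$ is a differential of $K$. Call a place \emph{plain} if $j$ and $j'$ are unramified there and take values outside $\{0,1728,\infty\}$. All but $O(g+h)$ places are plain. The poles of $\Omega$ are simple, and by property (ii) its plain poles lie in $S\triangle S'$.

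We claim that $\Omega$ vanishes at every plain $x\in S\cap S'$. Let $z$ be a uniformiser at $x$ and $w^{p-1}=z$. Since $\varpi^{p-1}$ has a double zero at $x$, we can write
$$\varpi=(a_0+a_1z+a_2z^2+\cdots)\,w^p\,dw,\qquad a_0\neq0.$$
The Cartier operator sends this to $a_1^{1/p}w\,dw$ plus terms of higher order. It also fixes the logarithmic form $\varpi$, whence $a_1=0$. The same holds for $\varpi'$. So $f$ is a unit of $k[[z]]$ without linear term, and the claim follows.

If $\Omega\neq0$, counting its zeros and poles gives
$$\tfrac13\#S\,\leq\,\#(S\cap S')-\#(S\triangle S')\,\ll\,g+h.$$
This contradicts (\ref{manyss}). Hence $f=f_1^p$ in $K^s$. Applying the Cartier operator to $\varpi'=f_1^p\varpi$ gives $f_1=f$. Thus $f=c\in\FF_p^\times$, and $q'/q^c$ is a $p$-th power.
\end{proof}

\section{Rigidity}
\label{sec:rigid}

In this section $p$ is arbitrary, $m\geq2$ is even and $n=80m$. We first show that near a supersingular point the character modulo $p^n$ determines the formal group to high order. Then we deduce linearity modulo $p^m$.

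\begin{Proposition}\label{local}
Consider two separable maps $\operatorname{Spec}k[[z]]\to Y$ centred at $y$ and $y'$, and let $t,t'$ be the pullbacks of local parameters. Suppose that $y$ is supersingular, that the two characters agree modulo $p^n$, and that
$$\ord(dt)+\ord(dt')\leq p^{3m}\ord(t).$$
Then $y'$ is supersingular. If $\pi_m,\pi_m'$ are the coordinates of any lifts to $I_m$, there exists $\gamma\in\OO^\times$ with $\pi_m'\equiv\gamma_*(\pi_m)\bmod t^{p^{5m}}$.
\end{Proposition}

\begin{proof}
Lift $\pi_m$ to a point of $I_n$ with coordinate $\pi$, and write $L=k((z))(\pi)=k((w))$. Normalise the valuation by $v(\pi)=1$, so that $v(t)<p^n$. The different does not increase under base change. Therefore
$$\delta:=v(d\pi/dw)\leq v(dt/dz)\leq p^{n+3m}.$$
Call an integer $i<n$ \emph{admissible} if $2i\geq n+3m+3$. Then $p^{n+3m}\leq p^{2i}/8$.

\emph{Step 1: automorphisms close to the identity.} Let $i$ be admissible. By (\ref{approx}), $(1+p^i)_*(\pi)-\pi$ has valuation $p^{2i}>2\delta$. Hensel's lemma gives a continuous $k$-automorphism $\sigma_i$ of $L$ with
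$$\sigma_i\pi=(1+p^i)_*(\pi),\qquad v(\sigma_iw-w)=p^{2i}-\delta.$$
It fixes $t$. Since $v(\sigma_iz-z)>v(dt/dz)$, it also fixes $z$. So $\sigma_i$ is an element of inertia with $\chi(\sigma_i)\equiv1+p^i\bmod p^n$.

It follows that $\chi'$ is ramified, so $y'$ is supersingular. Lift $\pi_m'$ to a coordinate $\pi'$ on $I_n$. Then $L=k((z))(\pi')$ and $\sigma_i\pi'=(1+p^i)_*(\pi')$. As before, $v(d\pi'/dw)\leq p^{n+3m}$. From
$$p^{2i}v(\pi')=v(\sigma_i\pi'-\pi')\geq p^{2i}-\delta$$
we get $v(\pi')\geq7/8$.

For $u$ in the maximal ideal of $k[[w]]$ put
$$\Phi_i(u)=\sigma_iu-_\Gamma u-_\Gamma u^{p^{2i}}.$$
This map is $\OO$-linear and preserves congruences. Call $u$ \emph{$B$-equivariant} if $v(\Phi_i(u))\geq B$ for all admissible $i$. By (\ref{approx}), both $\pi$ and $\pi'$ are $p^{2n-2}$-equivariant. Let $\lambda(u)\,dw$ be the pullback along $u$ of the normalised invariant differential of $\Gamma$. Then $\lambda$ is additive for $+_\Gamma$, and $v(\lambda(u))=v(du/dw)$.

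\emph{Step 2: removing one digit.} Let $u$ be $B$-equivariant, where $p^{n+3m+7}\leq B\leq p^{2n-2}$. We claim that $v(u)\geq1$, and that there are $\beta\in\FF_{p^2}$ and a $(B/p^7)$-equivariant $u_1$ with
$$v(u-_\Gamma\beta\pi-_\Gamma u_1^p)\geq B/p^7,\qquad v(\lambda(u)-\beta\lambda(\pi))>p^{n+3m}.$$

Let $i$ be maximal with $2p^{2i+2}\leq B$. Then $p^{2i}>B/p^5$, and $i$ and $i+1$ are admissible. For $l\in\{i,i+1\}$ and $\epsilon=\sigma_lw-w$, Taylor's formula gives
$$u^{p^{2l}}\equiv\lambda(u)\epsilon,\qquad\pi^{p^{2l}}\equiv\lambda(\pi)\epsilon\pmod{\epsilon^2}.$$
Put $a=\lambda(u)/\lambda(\pi)$ and $b=u/\pi$. Since $v(a)\geq-\delta$, we obtain
$$v(b^{p^{2l}}-a)\geq p^{2l}-3\delta\geq\tfrac58p^{2l}.$$
Comparing the two values of $l$ gives $v(b^{p^2}-b)\geq5/8$. Hence $b$ is integral and $v(b-\beta)\geq5/8$ for some $\beta\in\FF_{p^2}$. It follows that $v(a-\beta)\geq\frac58p^{2i}$.

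Thus the derivative of $u-_\Gamma\beta\pi$ has valuation at least $\frac58p^{2i}$. Separating the powers of $w$ with exponent prime to $p$, we write $u-_\Gamma\beta\pi=u_1^p+\rho$ with $v(\rho)\geq\frac58p^{2i}$. Then $u_1^p$ is $\frac58p^{2i}$-equivariant, and so $u_1$ is $\frac58p^{2i-1}$-equivariant. As $\frac58p^{2i-1}\geq B/p^7$, the claim is proved.

\emph{Step 3: conclusion.} Starting from $u=\pi'$ and $B=p^{2n-2}$, we may apply Step 2 successively $10m+1$ times, because $2n-2-70m\geq n+3m+7$. The first $10m$ digits define $\gamma\in\OO$, and the last application shows that the remainder has valuation at least $1$ before it is raised to the power $p^{10m}$. Hence
$$v(\pi'-\gamma(\pi))\geq p^{10m}.$$
The first digit is non-zero since $v(\lambda(\pi'))\leq p^{n+3m}$. So $\gamma$ is a unit and $v(t')=v(t)$.

Put $r=5m$ and raise the congruence to the power $p^{n-r}$. This fixes the coefficients of $\gamma$, and the precision becomes $p^{n+r}>v(t^{p^r})$. By (\ref{approx}) the coordinates on $I_r$ satisfy $\pi_r'\equiv\gamma_*(\pi_r)\bmod t^{p^r}$. Projecting to $I_m$ gives the assertion.
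\end{proof}

Let $C$ be the smooth projective curve with function field $k(j,j')$. We write $e_x$ for the ramification index of $j$ at $x\in C$. Consider the preimage in $I_m\times I_m$ of the plane curve $(j,j')(C)$. On a branch of this preimage above a point of $S\cap S'$ we denote the two coordinates $X_m$ by $\pi,\pi'$.

\begin{Definition}
Let the pair be linear modulo $p^m$. A point $x\in C$ with $j(x)$ supersingular is \emph{rigid} if $j'(x)$ is supersingular and, on a branch above $x$ with $q'=q^c$, there is $\gamma\in\OO^\times$ such that
$$\pi'\equiv\gamma_*(\pi)\bmod t^{p^{5m}},\qquad\kappa_{y,y'}\Nrd(\gamma)\equiv c\bmod p^m.$$
\end{Definition}

The group $\Gal(I_m/\PP^1)^2$ permutes the branches above $x$ transitively, so the condition holds for all of them if it holds for one.

\begin{Proposition}\label{linearpm}
Suppose that $p^m/(g+1)$ is large and $\chi\equiv\pm\chi'\bmod p^{80m}$. Then the pair is linear modulo $p^m$. Moreover, the sum of the $e_x$ over the non-rigid supersingular points of $C$ is $O(p^{-m}\deg_Cj)$.
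\end{Proposition}

\begin{proof}
Let $\tilde K$ be generated over $K$ by two copies of $k(I_m)$, one above $j$ and one above $j'$. By hypothesis it has bounded degree over the compositum of $K$ with either copy. In particular $[\tilde K:K]\ll p^m$. Two applications of Castelnuovo's inequality \cite[Theorem 3.11.3]{St} bound its genus by $O(p^mg+p^{2m}h)=O(p^{2m}h)$. The same bound therefore holds for the ramification divisors of the two maps to $Y$, for the number of zeros of $\varpi$, and for the number of cuspidal or supersingular places of either map. Over $\tilde K$ the characters of the two universal curves are trivial modulo $p^m$, so they agree modulo $p^n$ without a sign.

Call a place of $\tilde K$ at which $j$ is supersingular \emph{good} if
$$\ord(dt)+\ord(dt')+\ord(\varpi)\leq p^{3m}\ord(t).$$
The sum of $\ord(t)$ over all supersingular places is at least $h/12$. The places that are not good contribute $O(p^{-m}h)$, so the good ones contribute at least $h/24$.

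At a good place $x$, Proposition \ref{local} and property (iii) give
$$q'=q^{c_x}\eta,\qquad c_x=\kappa_{y,y'}\Nrd(\gamma),\qquad\ord(\eta-1)\geq(p^{5m}-1)\ord(t),$$
modulo $p^m$-th powers. If $\eta$ is a $p^l$-th power with $l<m$, then
\begin{equation}\label{small}
\ord\bigl(\dlog(\eta^{1/p^l})/\varpi\bigr)\geq(p^{4m+1}-2-p^{3m})\ord(t)\geq p^{4m}\ord(t).
\end{equation}

We show by induction on $i\leq m$ that $q'=q^cu^{p^i}$ for some integer $c$ and some $u\in\tilde K^\times$. This is trivial for $i=0$. Given such a relation, at a good place we have $\eta=q^{c-c_x}u^{p^i}$ modulo $p^m$-th powers. If $c-c_x=p^la$ with $l<i$ and $p\nmid a$, then $\dlog(\eta^{1/p^l})=a\varpi$, contrary to (\ref{small}). Hence $c\equiv c_x\bmod p^i$.

Now let $i<m$ and $f=\dlog(u)/\varpi$. At a good place, $f$ differs from $\dlog(\eta^{1/p^i})/\varpi$ by an element of $\FF_p$. So $f^p-f$ has at least $p^{4m}h/24$ zeros by (\ref{small}). At a place where both curves have good ordinary reduction, $\ord(q)$ and $\ord(q')$ are divisible by $p^m$, and so $\dlog u$ is regular. Its other poles are simple. Therefore $\deg f\ll p^{2m}h$ and $\deg(f^p-f)\ll p^{2m+1}h$. This forces $f\in\FF_p$. Hence $u$ is a power of $q$ times a $p$-th power, which completes the induction.

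For $i=m$ we obtain $q'=q^c$ with $c\equiv c_x\bmod p^m$ at every good place. So $c$ is a unit, and every point of $C$ below a good place is rigid. Finally, the places above $x\in C$ contribute at least $e_x[K:k(C)]/12$ to the sum of the $\ord(t)$. Since $h=[K:k(C)]\deg_Cj$, the last assertion follows.
\end{proof}

\section{Heights}
\label{sec:height}

In this section $K=k(j,j')=k(C)$, and the pair is linear modulo $p^m$. Our aim is the following bound.

\begin{Proposition}\label{height}
Let $p^m$ be large.
\begin{enumerate}
\item[(a)] If $m=1$, then $h\ll g+p/\log\log p$.
\item[(b)] If $m$ is even and the non-rigid supersingular points satisfy $\sum e_x\ll p^{-m}h$, then $h\ll g+p^m$.
\end{enumerate}
\end{Proposition}

For $a\neq\infty$ let $\varrho(a)$ be the different exponent of $Y\to\PP^1$ above $a$, divided by the ramification index, and put $\varrho(\infty)=1$. The Kodaira--Spencer isomorphism gives $\sum\varrho(a)=13/6$. Explicitly, $\varrho(0)=2/3$ and $\varrho(1728)=1/2$ if $p\geq5$, and $\varrho(0)=7/6$ if $p\leq3$. If $d_x$ is the different exponent of $j$ at $x$, Riemann--Hurwitz reads
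$$2g-2=h/6+\sum_{x\in C}\bigl(d_x-\varrho(j(x))e_x\bigr).$$
Call $x$ \emph{deficient} if its term is negative. A deficient pole of $j$ is tame. At any other deficient point, the local field of $Y$ does not embed into $K_x$ over that of $\PP^1$. If $p\geq5$, such a point has $e_x<o$, with $o\in\{2,3\}$ as in Section \ref{sec:gen}.

We distinguish three types of points $x\in C$:
\begin{enumerate}
\item[(1)] $j$ and $j'$ have poles of orders $r,s\leq100$, and $p\nmid r$;
\item[(2)] $j(x)$ and $j'(x)$ are ordinary and lie in $\{0,1728\}$;
\item[(3)] $x$ is deficient, $j(x)$ is supersingular, and in case (b) $x$ is rigid.
\end{enumerate}
Let $n_1,n_2$ be the numbers of points of the first two types, and let $n_3$ be the sum of the $e_x$ over the third type.

\begin{Lemma}\label{szpiro}
We have $h\ll g+n_1+n_2+n_3$.
\end{Lemma}

\begin{proof}
Deficient points outside $S$ contribute at least $-1$ each, and those in $S$ at least $-\frac76e_x$. By (\ref{chisquare}), Lemma \ref{symdiff} and our hypothesis, we may ignore $S'\setminus S$, and in case (b) the non-rigid points, at the cost $O((g+h)/p^m)$.

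At a remaining deficient point with $j(x)$ ordinary, $\chi^2$ is ramified modulo $p$. So is $\chi'^2$, and the point has type (2). At a remaining deficient pole of $j$, both Igusa covers are tame. Hence $\ord(q)$ is prime to $p$, so is $\ord(q')$, and $j'$ has a pole. At most $h/50$ points have $r>100$ or $s>100$. Since $1/50<1/6$, the lemma follows.
\end{proof}

Fix an exponent $c$ for the pair. Let $D\subset I_m\times I_m$ be the reduced union of those components of the preimage of the plane curve on which $q'=q^c$. Given a lift of $j$ to $I_m$, there is a lift of $j'$ satisfying this relation, and there are only $O(1)$ of them. So $D$ maps onto $C\times_{\PP^1}I_m$ with bounded degree, and both projections of $D$ have degree $O(h)$.

For a branch $b$ of $D$ above a point of type (1) or (2) put $\mu_b=1$. For type (3) put $\mu_b=\ord_b(\pi)$. Let $\theta_1=\theta_2=p^m$ and $\theta_3=1$. Up to absolute factors, $\theta_i$ is the number of points of $I_m$ above a value of $j$ of type $(i)$. Intersecting $D$ with the fibres over these points gives
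\begin{equation}\label{mass}
\theta_in_i\,\ll\sum_{b\text{ of type }(i)}\mu_b\,\ll\,\theta_ih.
\end{equation}

\begin{Lemma}\label{classes}
Fix $m$ and $c$. The branches of type $(i)$, taken over all linear pairs with exponent $c$, can be divided into $O(N_i)$ classes such that distinct branches of one class satisfy
$$(b\cdot b')\geq M_i\mu_b\mu_{b'}.$$
Moreover, the $\delta$-invariant of each branch satisfies $2\delta(b)\geq M_i\mu_b(\mu_b-1)$. Here
$$\begin{array}{c|ccc}
i&1&2&3\\\hline
N_i&p^m&p^{2m}&p^m\\
M_i&1&p^m&\lfloor p^{2m}/4\rfloor
\end{array}$$
\end{Lemma}

\begin{proof}
\emph{Type (1).} The class of a branch is its centre, a pair of cusps with labels $a^2,a'^2$ as in property (i). Taking valuations in $q'=q^c$ gives $a'^2s\equiv ca^2r\bmod p^m$. This leaves $O(p^m)$ centres.

\emph{Type (2).} Again the class is the centre, and there are $O(p^{2m})$ of these. Use the local coordinates $\hat q-1$ and $\hat q'-\hat q^c$. On a branch, $\hat q'/\hat q^c$ is a $p^m$-th power, so the second coordinate has order at least $p^m$. Suppose that the first has orders $e_1,e_2$ on two branches. The resultant of their Weierstra\ss\ polynomials then has order at least $e_1e_2\min(p^m/e_1,p^m/e_2)\geq p^m$.

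\emph{Type (3), case (a).} Here $e=e_x<o$, and $j'(x)$ is supersingular by Lemma \ref{symdiff}. The stabiliser of a supersingular point of $I_1$ is tame. Choose local coordinates $X,X'$ on which the stabilisers act by scalars. Then $K_x=k((X^{(p-1)o/e}))$.

On the branch, $X$ has bounded order $e_1$, so $\varpi$ has order $(p+1)e_1-1$. If $X'$ has order $e_2$, then $\varpi'$ has order at least $(p+1)e_2-1$, with equality when $p\nmid e_2$. Hence $e_2=e_1$. The unit $X'/X$ is an eigenvector of inertia and therefore lies in $K_x$. So the branch is a smooth graph
$$X'=f(X)=\xi X+\cdots\in X\,k[[X^{(p-1)o/e}]],$$
and $\mu_b=1$. Inertia acts on $X'$ through a group of order $(p-1)o/e>p-1$, so $j'(x)\in\{0,1728\}$. This leaves $O(1)$ centres. The centre and $c$ determine $\xi^{p+1}$. We let the class consist of the centre, $e$ and $\xi$.

For two branches of one class write $f_2^{-1}\circ f_1=X+aX^{l+1}+\cdots$ with $a\neq0$. Then $el=(p-1)oi$ for some $i\geq1$. This automorphism preserves $\varpi$, which has order $p$, and so $p\mid l+1$. Hence $oi\equiv e\bmod p$. Since $oi>e$, we get $oi>p$ and $l>p(p-1)/2$, as required.

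\emph{Type (3), case (b).} By rigidity and (\ref{approx}), the branch satisfies
\begin{equation}\label{graph}
\pi'\equiv\gamma(\pi)\bmod t^{p^m},\qquad\ord(t^{p^m})=p^{2m-1}(p-1)\mu_b.
\end{equation}
Its class consists of its centre and of $\gamma\bmod p^m\OO$. In the coordinates $X_m$ and $X_m'-\gamma(X_m)$, every branch $b$ of the class has multiplicity $\mu_b$ at the first $M_3$ infinitely near points of the first axis. This gives both inequalities.

It remains to count the classes. As $x$ is deficient, some element of inertia acts on $\pi$ by $(a\zeta)_*$ with $\zeta\neq\pm1$. It acts on $\pi'$ by some $(a'\zeta')_*$, and $q'=q^c$ gives $a^2\equiv a'^2\bmod p^m$. Applying it to (\ref{graph}) yields
$$\gamma\zeta\gamma^{-1}\equiv(a'/a)\zeta'$$
modulo $p^m\OO$, or modulo $p^{m-1}\OO$ if $p=2$. In particular $\zeta'\neq\pm1$. So there are $O(1)$ possibilities for the centre, for $\zeta$ and $\zeta'$, and for $a'/a\bmod p^m$.

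With these fixed, two solutions $\gamma$ differ by a unit that commutes with $\zeta$ to the same modulus and has reduced norm $1$ modulo $p^m$. For $p\geq5$, the centraliser of $\zeta$ in $\OO/p^m\OO$ is $W_m(\FF_{p^2})$, which has $(p+1)p^{m-1}$ units of norm one. For $p\leq3$, such a unit lies in $\ZZ_p[\zeta]+p^{m-O(1)}\OO$, and the norm condition again leaves $O(p^m)$ residues.
\end{proof}

In case (a) we need several curves at once. For $\nu$ prime to $p$ let $C_\nu$ be the normalisation of $C\times_{\PP^1}X_0(\nu)$. It maps to $\PP^1\times\PP^1$ by $(j_\nu,j')$, where $j_\nu$ is the invariant of the quotient curve. Each component carries a linear pair with exponent $c/\nu$.

\begin{Lemma}\label{hecke}
Let $E/K$ have invariant $j$, and let $\mathcal P$ be a set of primes $\ell\neq p$ for which $E$ has no $K$-rational $\ell$-isogeny. For $\nu$ composed of primes in $\mathcal P$, the curves $C_\nu$ map birationally onto their images, and these images have no common components.
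\end{Lemma}

\begin{proof}
Let $\Sigma$ be the group of those $\sigma\in\Gal(K^s/k(j'))$ for which there is an isogeny $E\to E^\sigma$ of degree prime to $p$. Since $\operatorname{End}(E)=\ZZ$, it acts on the tree of lattice classes in $V_\ell E$. For $\ell\in\mathcal P$, its subgroup of finite index $\Gal(K^s/K)$ fixes the vertex $T_\ell E$, but no other vertex and no edge. Having a finite orbit, $\Sigma$ fixes a vertex or an edge. So it fixes $T_\ell E$. Thus a cyclic isogeny of degree prime to $p$ between conjugates of $E$ has degree prime to every $\ell\in\mathcal P$.

A point of $C_\nu$ above the geometric generic point of the $j'$-line is a conjugate of $j$ together with a cyclic subgroup of order $\nu$. If such points of $C_\nu$ and $C_{\nu'}$ have the same image, the two conjugates are linked by a cyclic isogeny of degree dividing $\nu\nu'$. So they are equal. Since $\operatorname{End}(E)=\ZZ$, the subgroups are equal too.
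\end{proof}

\begin{proof}[Proof of Proposition \ref{height}]
Fix a type $(i)$. Take finitely many $\nu$ as in Lemma \ref{hecke}, each equal to $1$ or a prime power, and all in one square class modulo $p^m$. Form the curves $D_\nu\subset I_m\times I_m$ attached to the $C_\nu$, with a common exponent. Their projections have degree $O(\nu h)$. Suppose that above each point of type $(i)$ of $C$ there are at least $\lambda_\nu$ points of that type on $C_\nu$, with the same ramification index. Put
$$w_\nu=\lambda_\nu/\nu,\qquad\Lambda=\sum\lambda_\nu^2/\nu.$$

The Hodge index theorem gives $(\sum w_\nu D_\nu)^2\ll h^2(\sum\lambda_\nu)^2$. Since $D_\nu$ has $O(\nu h)$ components, adjunction gives $2\delta(D_\nu)\leq D_\nu^2+O(p^{2m}\nu h)$. Therefore
$$\sum_\nu2w_\nu^2\,\delta(D_\nu)+\sum_{\nu\neq\nu'}w_\nu w_{\nu'}\,D_\nu\cdot D_{\nu'}\,\ll\,h^2\Bigl(\sum\lambda_\nu\Bigr)^2+p^{2m}h\Lambda.$$
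Give a branch $b$ of $D_\nu$ the weight $w_b=w_\nu$. By Lemma \ref{classes} the left hand side is at least
$$M_i\sum_{\text{classes}}\Bigl(\sum_{b\text{ in the class}}w_b\mu_b\Bigr)^2-M_i\sum_bw_b^2\mu_b.$$
For all three types we have $M_i\theta_i^2/N_i\gg p^m$ and $M_i\theta_i\leq p^{2m}$. By (\ref{mass}) and Cauchy--Schwarz, the first term is $\gg p^m\Lambda^2n_i^2$ and the second is $O(p^{2m}h\Lambda)$. We conclude that
\begin{equation}\label{amplified}
n_i\,\ll\,\frac{h\sum\lambda_\nu}{p^{m/2}\Lambda}+\Bigl(\frac{hp^m}{\Lambda}\Bigr)^{1/2}.
\end{equation}
With the single value $\nu=1$, this and Lemma \ref{szpiro} prove (b). They also prove (a) when $h>p^2$.

So let $m=1$ and $h\leq p^2$. If $E$ has rational isogenies of distinct prime degrees $\ell_1,\dots,\ell_r\neq p$, then $j$ factors through $X_0(\prod\ell_i)$, and $\prod(\ell_i+1)\leq h$. Hence there are $O(\log p)$ such primes, and the sum of their reciprocals is $O(\log\log\log p)$. Among the other primes $\ell\leq p^{1/10}$ with $\ell\equiv1\bmod12$ we can therefore find a set $\mathcal P$, contained in one square class modulo $p$, with $\sum_{\ell\in\mathcal P}1/\ell\gg\log\log p$.

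For types (2) and (3) we take $\nu=\ell\in\mathcal P$. The curve with invariant $j(x)$ has an endomorphism of degree $\ell$ that commutes with its automorphisms. This gives a point of $X_0(\ell)$ above $(j(x),j(x))$ at which both projections are unramified. So we may take $\lambda_\ell=1$.

For type (1) we take $\nu=\ell^2$. Multiplying the Tate period by a primitive $\ell$-th root of unity gives a cyclic $\ell^2$-isogeny over $K_x$ and preserves the pole order. So we may take $\lambda_{\ell^2}=\ell-1$.

In both cases $\Lambda\gg\log\log p$ and $\sum\lambda_\nu\leq p^{1/5}$. Now (a) follows from (\ref{amplified}) and Lemma \ref{szpiro}.
\end{proof}

\section{Isogenies}
\label{sec:isog}

In this section we prove the two theorems of the introduction. In both cases the height bound lets us descend to $\FF_{p^2}$, where the following criterion applies. Its proof is a variant of the usual argument for effective isogeny theorems under the Riemann hypothesis, compare \cite{Se}.

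\begin{Proposition}\label{deligne}
Let $K=k(j,j')$. Suppose that the pair is linear modulo $p^m$, that its plane curve is defined over $\FF_{p^2}$, and that $p^m/(g+h)$ is large. Then $j$ and $j'$ are the invariants of geometrically isogenous curves.
\end{Proposition}

\begin{proof}
Choose the standard elliptic curve over $\FF_p(j)$ with invariant $j$ and good reduction outside $\{0,1728,\infty\}$. Let $E,E'$ be its pullbacks along $j,j'$ to $\FF_{p^2}(j,j')$. Let $U\subset C$ be the open set on which $j$ and $j'$ avoid these three values, and let $V,V'$ be the associated $\ell$-adic sheaves on $U$.

Put $Q=p^{2m}$. At $x\in U(\FF_Q)$ write the two traces of Frobenius as $p^mu_x$ and $p^mu_x'$, so that $u_x,u_x'\in[-2,2]$. At all but $O(ph)$ points both fibres are ordinary. There the traces are congruent modulo $Q$ to the unit roots, which are the values of $\chi$ and $\chi'$ at Frobenius. By the arithmetic form of (\ref{chisquare}) the traces agree up to sign modulo $p^m$, or modulo $p^{m-1}$ if $p=2$. Hence the fixed polynomial
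$$R(u,u')=\prod_{|i|\leq8}(u-u'-i/2)^2(u+u'-i/2)^2$$
vanishes at $(u_x,u_x')$. Consequently $\sum_xR(u_x,u_x')\ll ph$.

Suppose that $E$ and $E'$ are not geometrically isogenous. Each of $V,V'$ has geometric monodromy group $\mathrm{SL}_2$ \cite[Section 3.5]{De}. If the joint group were smaller than $\mathrm{SL}_2\times\mathrm{SL}_2$, Goursat's lemma and the equality of determinants would give $V\cong V'$ over a finite extension. This is excluded by the isogeny theorem over global function fields, see \cite{Za}.

So $\Sym^aV\otimes\Sym^bV'$ is geometrically irreducible and non-trivial for $(a,b)\neq(0,0)$. For bounded $a,b$ its $H^1_c$ has dimension $O(g+h)$. Indeed, adjoining level structures makes both curves semistable on a cover of bounded degree and genus $O(g+h)$, and there the tame Euler characteristic formula applies.

Expand $R$ in the characters of $\mathrm{SU}(2)\times\mathrm{SU}(2)$. Its constant term $r_0$ is positive, since $R\geq0$ and $R\neq0$. Deligne's bound \cite[Th\'eor\`eme 3.3.1]{De} now gives
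$$\sum_{x\in U(\FF_Q)}R(u_x,u_x')=r_0p^{2m}+O\bigl((g+h)p^m\bigr).$$
Thus $p^m\ll g+h$, a contradiction.
\end{proof}

For the descent, let $K=k(j,j')$ and let $\Psi$ be the irreducible equation of the plane curve, normalised to have a coefficient equal to $1$. Let $\Psi^\varphi$ be obtained by raising all coefficients to the power $p^2$. The function $\Psi^\varphi(j,j')$ has at most $2h^2$ poles. If it has more zeros than this, then it vanishes, so $\Psi^\varphi=\Psi$ and the curve is defined over $\FF_{p^2}$.

\begin{Theorem}\label{mainp}
Let $p>c_1(g+1)$ with $c_1$ large, and let $E,E'$ be non-isotrivial elliptic curves over $K$. Suppose that $\#(S\cap S')\geq\frac23\#(S\cup S')$, or that their Hasse invariants agree. Then they are geometrically isogenous. In particular, Question (B) has a positive answer in this range.
\end{Theorem}

\begin{proof}
The second hypothesis implies the first, by Lemma \ref{symdiff} and (\ref{manyss}). So the pair is linear modulo $p$ by Proposition \ref{linearp}. We replace $K$ by $k(j,j')$, which does not increase the genus. By Proposition \ref{height}(a), the ratio $(g+h)/p$ is as small as we please once $c_1$ is large.

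Supersingular invariants lie in $\FF_{p^2}$, so $\Psi^\varphi(j,j')$ vanishes on $S\cap S'$. By (\ref{chisquare}), Lemma \ref{symdiff} and (\ref{manyss}), this set has at least $ph/12-O(g+h)>2h^2$ elements. Hence the plane curve is defined over $\FF_{p^2}$, and Proposition \ref{deligne} applies with $m=1$.
\end{proof}

\begin{Theorem}\label{mainpn}
Let $p^n>c_0(g+1)^{480}$ with $c_0$ large. Two non-isotrivial elliptic curves over $K$ with isomorphic group schemes $\ker(F^n)$ are isogenous. In particular, Question (A) has a positive answer.
\end{Theorem}

\begin{proof}
By Theorem \ref{mainp} we may assume $p\leq c_1(g+1)$. Let $c_2$ be large, and let $m$ be the least even integer with $p^m>c_2(g+1)$. Then $p^m\leq c_1^2c_2(g+1)^3$, so $n\geq160m$ if $c_0\geq(c_1^2c_2)^{160}$. Thus Proposition \ref{linearpm} applies both to $m$ and to $2m$.

Replace $K$ by $k(j,j')$. The pair is linear modulo $p^{2m}$, and Proposition \ref{height}(b) at level $m$ gives $h\ll p^m$. Also, there is a point $x$ that is rigid at level $m$, because the $e_x$ over all supersingular points add up to at least $h$.

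Every supersingular elliptic curve has a model over $\FF_{p^2}$ with Frobenius endomorphism $-p$. Isomorphisms between the formal groups of such models commute with Frobenius. So they are defined over $\FF_{p^2}$, and so are the maps they induce on deformation spaces. For a suitable choice of the parameter $t$, rigidity therefore provides $J,J'\in\FF_{p^2}[[T]]$ with
$$j=J(t),\qquad j'\equiv J'(t)\bmod t^{p^{5m}}.$$
Then $\Psi(J,J')$ is divisible by $T^{p^{5m}}$, and hence so is $\Psi^\varphi(J,J')$. It follows that $\Psi^\varphi(j,j')$ vanishes at $x$ to order at least $p^{5m}/12>2h^2$. So the plane curve is defined over $\FF_{p^2}$. Since $g+h\ll p^m$, Proposition \ref{deligne} applies at level $2m$.
\end{proof}

By the reductions of Section \ref{sec:gen}, these two results give the theorems of the introduction over an arbitrary field of constants.

\begin{Remark}\label{sharp}
Some dependence on the genus is necessary. Take elliptic curves over $k(j)$ with invariants $j$ and $j+1$, each with at most three bad fibres. They are not geometrically isogenous. Adjoining a $(p-1)$-st root of the quotient of their Hasse invariants makes their Frobenius kernels isomorphic. This is a tame cover with $O(p)$ branch points, so its genus is $O(p^2)$. Thus the bound in Theorem \ref{mainp} cannot be lowered below the order of $\sqrt g$. We do not know whether that order suffices, nor whether the genus can be replaced by the gonality.
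\end{Remark}

\end{document}
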